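\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Hh}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sub-Weyl sup-norm bounds]{Sub-Weyl sup-norm bounds for dihedral Maass forms and Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a dihedral Maass cusp form of fixed level and spectral parameter $t$. We prove that $\|\phi\|_\infty\ll t^{39/118+\epsilon}\|\phi\|_2$. The exponent improves Huang's $3/8$ and is smaller than the Weyl exponent $1/3$. The same bound holds for the Eisenstein series $E(z,1/2+it)$ on compact sets, and for the Epstein zeta function of every positive definite real binary form on the critical line. This improves the exponent $1/3$ of Titchmarsh and Blomer. Both results come from one estimate for theta sums, which is uniform in an arbitrary quadratic twist.
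\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\R$ be a real quadratic field of discriminant $D$, and denote its conjugation by $\alpha\mapsto\alpha'$. Let $\chi$ be a primitive Hecke character of $K$ of conductor $\ff$ such that
\begin{equation}\label{chi}
\chi((\alpha))=\chi_0(\alpha)\sgn(\alpha\alpha')^{\delta}\,|\alpha'/\alpha|^{it},\qquad \delta\in\{0,1\},\quad t\ge2,
\end{equation}
where $\chi_0$ is a character of $(\mathcal O_K/\ff)^\times$, extended by zero. The dihedral form attached to $\chi$ by Maass \cite{Ma} is
\begin{equation}\label{phi}
\phi_\chi(x+iy)=\sqrt y\sum_{\fa}\chi(\fa)K_{it}(2\pi yN\fa)\bigl(e(xN\fa)+(-1)^\delta e(-xN\fa)\bigr).
\end{equation}
Here $\fa$ runs over the non-zero integral ideals and $e(x)=\exp(2\pi ix)$. It is a cuspidal newform of weight zero, level $DN\ff$ and Laplace eigenvalue $1/4+t^2$.

The sup-norm problem asks how large such a form can be in comparison with its $L^2$-norm. Throughout the paper we put
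\begin{equation}\label{thetaH}
\theta:=\frac{39}{118}=\frac13-\frac1{354},\qquad H:=t^{1/2-\theta}=t^{10/59}.
\end{equation}

\begin{thm}\label{thm:dihedral}
For every $\epsilon>0$ and every $\chi$ as above,
\begin{equation*}
\sup_{z\in\Hh}|\phi_\chi(z)|\ll_{K,\ff,\epsilon}t^{\theta+\epsilon}\|\phi_\chi\|_2 .
\end{equation*}
\end{thm}

\begin{rem}
The bound is unconditional and includes the neighbourhoods of the cusps. For the forms covered by Luo's estimate $\|\phi_\chi\|_4\ll t^\epsilon\|\phi_\chi\|_2$ (see \cite{Lu}), interpolation gives $\|\phi_\chi\|_p\ll t^{\theta(1-4/p)+\epsilon}\|\phi_\chi\|_2$ for all $p\ge4$.
\end{rem}

The series \eqref{phi} is a two-dimensional exponential sum. It is awkward to estimate directly, because the Bessel function has a turning point and the Hessian of the phase degenerates along curves that move with $x$. We avoid both difficulties by working with the elementary function
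\begin{equation}\label{f}
f(v):=t^{-1/2}\,W\bigl(|v|/\sqrt t\,\bigr)\,|v|^{-2it},\qquad v\in\R^2.
\end{equation}
Here $W$ is \emph{admissible}, which means that it is smooth, supported in a fixed compact subset of $(0,\infty)$, and satisfies $W^{(j)}\ll_j1$ for $j\ge0$.

For a Schwartz function $F$ on $\R^2$, define its partial Fourier transform by
\begin{equation*}
\tilde F(u_1,u_2):=\int_\R F(u_1,v)e(-vu_2)\,dv.
\end{equation*}
Given a lattice $L\subset\R^2$, a number $Y>0$, a vector $u_0\in\R^2$ and a real symmetric $2\times2$ matrix $B$, define the theta sum
\begin{equation}\label{Theta}
\Theta(F):=Y\sum_{u\in u_0+YL}F(u)\,e\bigl(\tfrac12\,u\cdot Bu\bigr).
\end{equation}
We shall see that $\phi_\chi(x+iy)$ is a combination of boundedly many sums $\Theta(\tilde f)$ with $Y=\sqrt y$. The main work is then the following estimate.

\begin{lem}\label{lem:key}
Let $W$ be admissible, let $L$ lie in a fixed compact set of lattices, and let $1/2\le Y\le H$. Then, uniformly in $u_0$ and $B$,
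\begin{equation*}
|\Theta(f)|+|\Theta(\tilde f)|\ll t^{\theta+\epsilon}.
\end{equation*}
\end{lem}

To prove it, we bound $|\Theta|^2$ by a sum over a lattice in $\R^4$ of the ambiguity function $A_f$, where
\begin{equation}\label{A}
A_F(h,\nu):=\int_{\R^2}F(v+h/2)\overline{F(v-h/2)}\,e(-\nu\cdot v)\,dv .
\end{equation}
Changing $B$, or replacing $f$ by $\tilde f$, changes this lattice but leaves the function $A_f$ as it is. The phase of $f$ is harmonic, and $A_f$ has an asymptotic formula without transition ranges (Lemma \ref{lem:stat}). Summing its absolute value would give the exponent $1/3$. To go further we use its oscillation, which is governed by
\begin{equation*}
4\sqrt{\pi t}\;\Re\sqrt{h\bar\nu},\qquad h,\nu\in\R^2=\C .
\end{equation*}
On each of the planes over which we sum, the fifth derivatives of this phase vanish simultaneously at no more than eight points (Lemma \ref{lem:fifth}). This allows us to apply the fifth derivative estimate of Heath-Brown \cite{HB}.

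The bound for $\Theta(f)$ gives our second theorem. Let $E(z,s)$ be the Eisenstein series for $SL_2(\Z)$. For a positive definite binary quadratic form $Q$ with real coefficients, let
\begin{equation*}
Z_Q(s):=\sum_{(m,n)\ne(0,0)}Q(m,n)^{-s}
\end{equation*}
be its Epstein zeta function, continued meromorphically from $\Re s>1$.

\begin{thm}\label{thm:eis}
For every $\epsilon>0$, every compact set $\Omega\subset\Hh$, every such form $Q$ and all $t\ge2$,
\begin{equation*}
\sup_{z\in\Omega}|E(z,1/2+it)|\ll_{\Omega,\epsilon}t^{\theta+\epsilon},\qquad Z_Q(1/2+it)\ll_{Q,\epsilon}t^{\theta+\epsilon}.
\end{equation*}
\end{thm}

For general Hecke--Maass forms, Iwaniec and Sarnak \cite{IS} lowered the local exponent $1/2$ to $5/12$ by amplification. Dihedral forms admit a more efficient amplifier. Using it, Huang \cite{Hu} obtained the exponent $3/8$ when $D$ is prime, $K$ has narrow class number one and $\chi$ is unramified. To our knowledge this was the best bound for dihedral forms. Our argument uses no amplifier.

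For Eisenstein series, amplification also gives $3/8$; see Young \cite{Yo}, and Huang and Xu \cite{HX} for a version that is uniform in the cusp. In 1934 Titchmarsh \cite{T1} proved that $Z_Q(1/2+it)\ll t^{1/3+\epsilon}$ for diagonal $Q$, and Fomenko \cite{Fom} later gave another proof. Blomer \cite[Theorem 1]{Bl} extended this to all $Q$, locally uniformly, and thus obtained the exponent $1/3$ for $E(z,1/2+it)$. Smaller exponents are known for special integral forms, such as $m^2+n^2$, for which $Z_Q$ factors into Dirichlet $L$-functions. The point of Theorem \ref{thm:eis} is that $Q$ and $z$ are arbitrary. On compact sets one expects the bound $t^\epsilon$ in both theorems, and this remains open.

Several of our ingredients are classical. Differencing, followed by Poisson summation and a higher derivative test, is van der Corput's way of passing the Weyl exponent for $\zeta(s)$; see \cite[Chapter V]{T2}. The non-degeneracy of the differenced phase of $f$ is also the basis of \cite{T1} and \cite{Bl}. The map $f\mapsto\tilde f$ is the usual change of polarisation in the Weil representation \cite{We}, and the formal properties of \eqref{A} are standard in phase space analysis \cite{Fol}.

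In Section \ref{sec:2} we express dihedral forms through the sums \eqref{Theta}. Section \ref{sec:3} reduces these sums to the ambiguity function. Section \ref{sec:4} contains the asymptotic analysis and the estimate for exponential sums. Lemma \ref{lem:key} and the two theorems are proved in Section \ref{sec:5}. We identify $(v_1,v_2)$ with $v_1+iv_2$, so that $v\cdot w=\Re(v\bar w)$. We also assume that $t$ is large, since all three statements are clear for bounded $t$.

\section{Binary theta series}\label{sec:2}

In this section implied constants may depend on $K$ and $\ff$. Let $\fb$ run over a fixed set of integral representatives, prime to $\ff$, of the narrow ideal classes. For each $\fb$ put
\begin{equation*}
\iota(\alpha):=(N\fb)^{-1/2}(\alpha,\alpha'),\qquad L:=\iota\bigl((N\ff)\,\fb\bigr).
\end{equation*}
Let $L^\#$ be the dual of $L$ with respect to $\langle u,w\rangle=u_1w_2+u_2w_1$. The form $u_1u_2$ is integral on $\iota(\fb)$, so $L\subset\iota(\fb)\subset L^\#$. The lattice $L^\#$ is the image of a fractional ideal, and hence $u_1u_2\neq0$ for $0\ne u\in L^\#$.

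A totally positive unit $\eta$ acts by $u\mapsto(\eta u_1,\eta^{-1}u_2)$. Fix such a unit $\eta>1$ that is congruent to $1$ modulo $\ff$ and acts trivially on all the finite groups $L^\#/L$. Taking $\alpha=\eta$ in \eqref{chi} gives
\begin{equation}\label{unit}
\eta^{2it}=1.
\end{equation}
Fix $W_0\in C_c^\infty(0,\infty)$ with $\sum_{k\in\Z}W_0(\eta^kr)=1$ for all $r>0$. In this section $f$ is given by \eqref{f} with $W(r)=W_0(r)/r$, that is,
\begin{equation*}
f(v)=W_0\bigl(|v|/\sqrt t\,\bigr)|v|^{-1-2it}.
\end{equation*}
For $\mu\in L^\#/L$ and $z=x+iy\in\Hh$ define
\begin{equation}\label{vartheta}
\vartheta_\mu(z):=\sum_{u\in\mu+L}F_z(u),\qquad F_z(u):=\sqrt y\,\tilde f(\sqrt y\,u)\,e(xu_1u_2).
\end{equation}

\begin{lem}\label{lem:fourier}
With $\kappa(t):=2\pi^{1/2+it}/\Gamma(1/2+it)$ we have
\begin{equation*}
\vartheta_\mu(z)=\kappa(t)\sqrt y\sum_{0\ne u\in(\mu+L)/\langle\eta\rangle}\Bigl|\frac{u_2}{u_1}\Bigr|^{it}K_{it}(2\pi y|u_1u_2|)\,e(xu_1u_2).
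\end{equation*}
\end{lem}

\begin{proof}
The vector $u=0$ contributes nothing to \eqref{vartheta}, since by \eqref{unit}
\begin{equation*}
\tilde f(0)=2\int_0^\infty W_0(v/\sqrt t\,)v^{-2it}\frac{dv}v=2\int_1^\eta v^{-2it}\frac{dv}v=0.
\end{equation*}
Let $u_1u_2\ne0$ and write $r=(u_1^2+v^2)^{1/2}$. The substitution $v\mapsto\eta^kv$ and \eqref{unit} give
\begin{equation*}
\tilde f(\eta^ku_1,\eta^{-k}u_2)=\int_\R W_0(\eta^kr/\sqrt t\,)\,r^{-1-2it}e(-vu_2)\,dv.
\end{equation*}
We sum over $k\ge-k_0$ and let $k_0\to\infty$. One integration by parts justifies passing to the limit, and Basset's integral \cite[(10.32.11)]{NIST} yields
\begin{align*}
\sum_{k\in\Z}\tilde f(\eta^ku_1,\eta^{-k}u_2)&=\int_\R\frac{e(-vu_2)\,dv}{(u_1^2+v^2)^{1/2+it}}\\
&=\kappa(t)\,|u_2/u_1|^{it}K_{it}(2\pi|u_1u_2|).
\end{align*}
It remains to apply this to $\sqrt y\,u$ for one $u$ in each orbit.
\end{proof}

\begin{lem}\label{lem:reduce}
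For all $z\in\Hh$,
\begin{equation*}
|\phi_\chi(z)|\ll t^{\epsilon}\|\phi_\chi\|_2\,\max_{\fb,\mu}|\vartheta_\mu(z)|.
\end{equation*}
\end{lem}

\begin{proof}
Fix an integral ideal $\fa$ and one of the four possible pairs of signs. There is exactly one $\fb$ such that $\fa\fb=(\alpha)$ for some $\alpha$ for which $(\alpha,\alpha')$ has these signs. This $\alpha\in\fb$ is unique modulo the group $U^+$ of totally positive units. Moreover $|\alpha\alpha'|/N\fb=N\fa$, and by \eqref{chi}
\begin{equation*}
\bar\chi(\fb)\chi_0(\alpha)|\alpha'/\alpha|^{it}=\chi(\fa)\sgn(\alpha\alpha')^\delta .
\end{equation*}
Each sign of $\alpha\alpha'$ occurs for two of the four pairs. Therefore Lemma \ref{lem:fourier} and \eqref{phi} give
\begin{equation*}
2\,[U^+:\langle\eta\rangle]\,\kappa(t)\,\phi_\chi(z)=\sum_\fb\bar\chi(\fb)\sum_{\alpha\in\fb/(N\ff)\fb}\chi_0(\alpha)\,\vartheta_{\iota(\alpha)}(z).
\end{equation*}
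We have $|\kappa(t)|^2=4\cosh\pi t$. By Hoffstein and Lockhart \cite{HL}, a Maass newform of fixed level, with first coefficient normalised as in \eqref{phi}, satisfies $\|\phi_\chi\|_2^2\gg t^{-\epsilon}/\cosh\pi t$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:invariance}
The function $\sum_{\mu\in L^\#/L}|\vartheta_\mu(z)|^2$ is invariant under $SL_2(\Z)$.
\end{lem}

\begin{proof}
Clearly $\vartheta_\mu(z+1)=e(\mu_1\mu_2)\vartheta_\mu(z)$. Put $f_z(v_1,v_2):=f\bigl((v_1z+v_2)/\sqrt y\bigr)$. As $f$ is radial, we have
\begin{equation*}
F_z=\widetilde{f_z},\qquad f_{-1/z}(v_1,v_2)=f_z(v_2,-v_1).
\end{equation*}
Fourier inversion in $w_2$ then shows that
\begin{equation*}
\int_{\R^2}F_z(w)e(-\langle w,u\rangle)\,dw=\int_\R f_z(w_1,-u_1)e(-w_1u_2)\,dw_1=F_{-1/z}(u).
\end{equation*}
By Poisson summation,
\begin{equation*}
\vartheta_\mu(-1/z)=|L^\#/L|^{-1/2}\sum_{\lambda\in L^\#/L}e(-\langle\lambda,\mu\rangle)\,\vartheta_\lambda(z).
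\end{equation*}
Thus both generators of $SL_2(\Z)$ act on the vector $(\vartheta_\mu)_\mu$ by unitary matrices.
\end{proof}

\begin{lem}\label{lem:cusp}
For $y\ge1$ we have $\vartheta_\mu(z)\ll t^\epsilon\bigl((t/y)^{1/2}+t^{1/6}\bigr)$.
\end{lem}

\begin{proof}
On $L^\#\setminus\{0\}$ we have $2\pi|u_1u_2|=cn$, where $c>0$ is fixed and $n$ is a positive integer. Each $n$ arises from $O(n^\epsilon)$ orbits of $\langle\eta\rangle$. Hence Lemma \ref{lem:fourier} gives
\begin{equation*}
\vartheta_\mu(z)\ll\sqrt y\sum_{n\ge1}n^\epsilon e^{\pi t/2}|K_{it}(cny)|.
\end{equation*}
We use the standard bounds (see \cite{Ba} and \cite[Section 3]{Te})
\begin{equation*}
e^{\pi t/2}K_{it}(r)\ll
\begin{cases}
t^{-1/4}\bigl(|r-t|+t^{1/3}\bigr)^{-1/4},&0<r\le2t,\\
e^{-r/5},&r>2t.
\end{cases}
\end{equation*}
The terms with $cny>2t$ contribute $O(1)$. The other terms occur only if $y\ll t$. The two of them for which $cny$ is closest to $t$ contribute $O(\sqrt y\,t^{-1/3+\epsilon})=O(t^{1/6+\epsilon})$. By comparison with an integral, the rest contribute $O(t^{1/2+\epsilon}/\sqrt y)$.
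\end{proof}

\section{Explicit formula for the square of a theta sum}\label{sec:3}

From now on $W$ is any admissible function, and $L$, $Y$, $u_0$, $B$ are as in Lemma \ref{lem:key}. Let $L^*$ be the dual of $L$ for the Euclidean inner product. Consider the lattice
\begin{equation*}
\Lambda:=\{(a,b)\in\R^2\times\R^2:\ a\in YL,\ \ b+Ba\in Y^{-1}L^*\},
\end{equation*}
and put $\xi(a,b):=e\bigl((b+Ba)\cdot(u_0+a/2)\bigr)$. For fixed $a$, the phase of $\xi$ is an affine function of $b$.

\begin{lem}\label{lem:square}
For every Schwartz function $F$ on $\R^2$,
\begin{equation}\label{square}
|\Theta(F)|^2=\frac1{\covol L}\sum_{(a,b)\in\Lambda}\xi(a,b)A_F(a,b),
\end{equation}
and
\begin{equation}\label{covariance}
A_{\tilde F}(a,b)=A_F(a_1-ib_2,\ b_1+ia_2).
\end{equation}
\end{lem}

\begin{proof}
Open the square and write the two variables as $v\pm a/2$. This gives
\begin{equation*}
|\Theta(F)|^2=Y^2\sum_{a\in YL}\ \sum_{v\in u_0+a/2+YL}F(v+a/2)\overline{F(v-a/2)}\,e(Ba\cdot v).
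\end{equation*}
Poisson summation in $v$ proves \eqref{square}. For a Schwartz function $G$ of one variable, Fourier inversion gives
\begin{equation*}
\int\hat G(s+\tfrac{a_2}2)\overline{\hat G(s-\tfrac{a_2}2)}e(-b_2s)\,ds=\int G(v-\tfrac{b_2}2)\overline{G(v+\tfrac{b_2}2)}e(-a_2v)\,dv.
\end{equation*}
The same identity holds with two different functions in the two factors. Applying it in the second coordinate proves \eqref{covariance}.
\end{proof}

Accordingly, we attach to $(a,b)$ the pair
\begin{equation}\label{cases}
(h,\nu):=
\begin{cases}
(a,b)&\text{in Case I, where }F=f,\\
(a_1-ib_2,\ b_1+ia_2)&\text{in Case II, where }F=\tilde f.
\end{cases}
\end{equation}
In both cases $R:=(|a|^2+|b|^2)^{1/2}=(|h|^2+|\nu|^2)^{1/2}$. The next lemma is a form of van der Corput's inequality, in which the localisation is carried out before the partial Fourier transform.

\begin{lem}\label{lem:vdc}
There is a fixed smooth function $\omega$, supported in the unit disc, such that in both cases
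\begin{equation*}
|\Theta(F)|^2\ll\frac t{H^2}|\Sigma|,\qquad \Sigma:=\sum_{(a,b)\in\Lambda}\xi(a,b)\,\omega(h/H)A_f(h,\nu).
\end{equation*}
\end{lem}

\begin{proof}
Fix a real smooth function $w$, supported in $|v|\le1/2$, with $\int w=1$. Put
\begin{equation*}
f^{s}(v):=f(v)\,w\Bigl(\frac{v-s}H\Bigr),\qquad \omega(h):=\int_{\R^2}w(v+h/2)w(v-h/2)\,dv.
\end{equation*}
Then $f=H^{-2}\int_{\R^2}f^s\,ds$, and $f^s=0$ unless $|s|\ll\sqrt t$. Let $F^s$ be $f^s$ in Case I, and its partial Fourier transform in Case II. By linearity and the Cauchy--Schwarz inequality,
\begin{equation*}
|\Theta(F)|^2\ll\frac t{H^4}\int_{\R^2}|\Theta(F^s)|^2\,ds.
\end{equation*}
Now insert Lemma \ref{lem:square} and use
\begin{equation*}
\int_{\R^2}A_{f^s}(h,\nu)\,ds=H^2\omega(h/H)A_f(h,\nu).
\end{equation*}
For fixed $t$ the functions $A_{f^s}$ form a bounded set in the Schwartz space of $\R^4$, so the sum and the integral may be interchanged.
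\end{proof}

\section{Oscillatory integrals and sums}\label{sec:4}

\subsection{Ambiguity function of $f$}
Define a smooth function of compact support in $(0,\infty)$ by $U(\pi r^2):=\pi r^3|W(r)|^2$. For $|h\nu|/t$ small, put
\begin{equation*}
\Phi(h,\nu):=8t\,\Re\int_0^\sigma\sqrt{1+s^2}\,ds,\qquad \sigma^2=\frac{\pi h\bar\nu}{4t}.
\end{equation*}
The choice of $\sigma$ affects only the sign of $\Phi$. Expanding the integrand, we find that
\begin{equation}\label{Phi}
\Phi(h,\nu)=4\sqrt{\pi t}\;\Re\Bigl(\sqrt{h\bar\nu}\,\bigl(1+J(h\bar\nu/t)\bigr)\Bigr),
\end{equation}
where $J$ is a fixed function, holomorphic near $0$, with $J(0)=0$.

\begin{lem}\label{lem:stat}
There is a constant $C>1$ with the following property. Let $|h|\le H$ and $R=(|h|^2+|\nu|^2)^{1/2}\ge t^{-1/5}$. If $C^{-1}|\nu|\le|h|\le C|\nu|$, then
\begin{equation}\label{asymp}
A_f(h,\nu)=\frac{U(|h|/|\nu|)}{\sqrt t\,|h|}\cos\Phi(h,\nu)+O\Bigl(\frac{1+R^{-2}}t\Bigr).
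\end{equation}
Otherwise $A_f(h,\nu)\ll(\sqrt t\,R)^{-10}$. Moreover $\supp U\subset[C^{-1},C]$.
\end{lem}

\begin{proof}
Put $\tau:=h/(2\sqrt t\,)$, so that $\tau=o(1)$. Replacing $v$ by $\sqrt t\,v$ in \eqref{A}, we get
\begin{equation*}
A_f(h,\nu)=\int_{\R^2}W(|v+\tau|)\overline{W(|v-\tau|)}\exp\bigl(-i\Re G(v)\bigr)\,dv,
\end{equation*}
where
\begin{equation*}
G(v):=2t\log\frac{v+\tau}{v-\tau}+2\pi\sqrt t\,\bar\nu v .
\end{equation*}
On any fixed annulus centred at $0$, the function $G$ is odd and holomorphic, and
\begin{equation*}
G'(v)=2\sqrt t\Bigl(\pi\bar\nu-\frac h{v^2-\tau^2}\Bigr),\qquad G''(v)=\frac{4\sqrt t\,hv}{(v^2-\tau^2)^2}.
\end{equation*}
In particular, every derivative of $G/(\sqrt t\,R)$ is bounded there. If $C$ is large and $|h|/|\nu|\notin[C^{-1},C]$, then $|G'|\gg\sqrt t\,R$ on the support of the integrand. Repeated integration by parts gives the bound claimed in this case. We may enlarge $C$ so that $\supp U\subset[C^{-1},C]$.

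Now let $|h|\asymp|\nu|\asymp R$. The critical points are $\pm v_0$, where
\begin{equation*}
v_0^2=\tau^2+\frac h{\pi\bar\nu},\qquad v_0=\frac\tau\sigma\sqrt{1+\sigma^2}.
\end{equation*}
We have $|v_0|\asymp1$ and $|G'(v)|\asymp\sqrt t\,R\,|v-v_0||v+v_0|$. The Hessian of $\Re G$ has signature zero and determinant $-|G''|^2$. The method of stationary phase \cite[Theorem 7.7.5]{Ho} therefore applies uniformly. It shows that $A_f(h,\nu)$ equals
\begin{equation*}
\frac{2\pi}{|G''(v_0)|}\sum_\pm W(|\pm v_0+\tau|)\overline{W(|\pm v_0-\tau|)}\exp\bigl(\mp i\Re G(v_0)\bigr)+O\Bigl(\frac1{tR^2}\Bigr).
\end{equation*}
Let $r>0$ satisfy $\pi r^2=|h|/|\nu|$. Then $|v_0\pm\tau|=r+O(|\tau|)$ and
\begin{equation*}
|G''(v_0)|=4\sqrt t\,|h|\,r^{-3}\bigl(1+O(|\tau|)\bigr).
\end{equation*}
These approximations cost $O(|\tau|/(\sqrt t\,|h|))=O(1/t)$. Finally,
\begin{equation*}
G(v_0)=4t\log\bigl(\sigma+\sqrt{1+\sigma^2}\bigr)+4t\sigma\sqrt{1+\sigma^2}=8t\int_0^\sigma\sqrt{1+s^2}\,ds,
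\end{equation*}
which proves \eqref{asymp}.
\end{proof}

\subsection{Fifth derivatives of the phase}
We write $\|D^5g\|$ for the largest absolute value of a fifth order partial derivative of $g$. For a finite set $\Sc\subset\R^2$ let $d_\Sc(b):=\min(1,\dist(b,\Sc))$, with $d_\emptyset=1$.

\begin{lem}\label{lem:fifth}
Fix $a\in\R^2$, let $(h,\nu)$ be given by \eqref{cases}, and let $g(b)$ be a local branch of $\Re\sqrt{h\bar\nu}$. There is a set $\Sc=\Sc(a)$ of at most eight points such that
\begin{equation*}
\|D^5g(b)\|\gg d_\Sc(b)
\end{equation*}
uniformly for all $a,b$ with $|h|\asymp|\nu|\asymp1$.
\end{lem}

\begin{proof}
In Case I we have $g(b)=\Re G(\bar b)$ with $G(\zeta)=\sqrt{a\zeta}$. Then
\begin{equation*}
\partial_1^5g=\Re G^{(5)}(\bar b),\qquad \partial_1^4\partial_2g=\Im G^{(5)}(\bar b).
\end{equation*}
Since $|G^{(5)}(\bar b)|\asymp1$, we can take $\Sc=\emptyset$.

In Case II put $p:=ih=b_2+ia_1$ and $q:=\bar\nu=b_1-ia_2$. Then $g=\Re\rho$ with $\rho^2=-ipq$, and
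\begin{equation*}
\partial_1^5g=\tfrac{105}{32}\,\Re(\rho q^{-5}),\qquad \partial_1^4\partial_2g=-\tfrac{15}{32}\,\Re(\rho q^{-4}p^{-1}).
\end{equation*}
Let $m:=\|D^5g(b)\|$. The numbers $\rho q^{-5}$ and $\rho q^{-4}p^{-1}$ have modulus $\asymp1$, so both have argument $\pi/2+O(m)$ modulo $\pi$. Taking their quotient gives
\begin{equation*}
\arg p\equiv\arg q+O(m)\pmod\pi .
\end{equation*}
The fourth power of the first number is $-p^2q^{-18}$, and its argument is $O(m)$ modulo $2\pi$. It follows that
\begin{equation*}
16\arg q\equiv\pi+O(m)\pmod{2\pi}.
\end{equation*}
Hence there is $\gamma\in\{\pi/16,3\pi/16,\dots,15\pi/16\}$ such that $\arg p$ and $\arg q$ are both $\gamma+O(m)$ modulo $\pi$. The imaginary parts of $qe^{-i\gamma}$ and $pe^{-i\gamma}$ are then $O(m)$, that is,
\begin{equation*}
b_1\sin\gamma+a_2\cos\gamma\ll m,\qquad b_2\sin\gamma-a_1\cos\gamma\ll m.
\end{equation*}
As $\sin\gamma\ne0$, the point $b$ lies within $O(m)$ of $(-a_2,a_1)\cot\gamma$. We let $\Sc$ consist of these points for the eight values of $\gamma$.
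\end{proof}

\subsection{Exponential sums}
We use the case $k=5$ of \cite[Theorem 1]{HB}, which rests on the work of Bourgain, Demeter and Guth \cite{BDG}. It states that if $\varphi$ is real and smooth, and $0<\lambda\le|\varphi^{(5)}|\le A\lambda$ on $(0,N)$, then
\begin{equation}\label{HB}
\sum_{n\le N}e(\varphi(n))\ll_{A,\epsilon}N^{1+\epsilon}\bigl(\lambda^{1/20}+N^{-1/20}+N^{-1/10}\lambda^{-1/50}\bigr).
\end{equation}

\begin{lem}\label{lem:sum}
Let $L'$ lie in a fixed compact set of lattices, and let $P\gg1$ and $T\ge1$. Let $\Xi$ be a smooth function supported in a fixed disc, with $|\Xi|+|\nabla\Xi|\ll1$. Let $g$ be real and smooth on the $c_0$-neighbourhood of $\supp\Xi$, where $c_0>0$ is fixed, with derivatives of orders five and six that are $O(1)$. Suppose that, for a set $\Sc$ of at most eight points, we have
\begin{equation*}
\|D^5g(\beta)\|\gg d_\Sc(\beta)\quad\text{whenever}\quad d_\Sc(\beta)\ge P^{-1/2}
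\end{equation*}
in this neighbourhood. Then, uniformly in $\beta_0,\ell\in\R^2$,
\begin{multline*}
\sum_{\beta\in\beta_0+P^{-1}L'}\Xi(\beta)\,e\bigl(Tg(\beta)+\ell\cdot\beta\bigr)\\
\ll P^{2+\epsilon}\bigl((T/P^5)^{1/20}+P^{-1/20}+T^{-1/50}\bigr).
\end{multline*}
\end{lem}

\begin{proof}
We may assume that $P$ is large. Choose six pairwise non-parallel primitive vectors of $L'$, of length $O(1)$. A binary quintic form is determined by its values at these vectors. Hence at every point, one of them, say $n$, satisfies $|\partial_n^5g|\gg\|D^5g\|$.

Fix a small constant $c>0$. Consider the half-open dyadic squares $\mathcal Q$ whose side is at most $c\,d$, where $d:=\inf_{\mathcal Q}d_\Sc$. The maximal such squares partition $\R^2\setminus\Sc$. On each of them $d_\Sc\asymp d$, and the side is $\asymp cd$. Only $O(1)$ squares of each size meet $\supp\Xi$. The squares with $d<P^{-1/2}$ lie within $O(P^{-1/2})$ of $\Sc$. Together with $\Sc$ they contain $O(P)$ points of the sum, which is acceptable.

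Let $\mathcal Q$ be one of the other squares meeting $\supp\Xi$. Choose $n$ as above at its centre, where $|\partial_n^5g|=m$, say. Then $d\ll m\ll1$. On $\mathcal Q$ the function $\partial_n^5g$ varies by $O(cd)$, so if $c$ is small enough we have $m/2\le|\partial_n^5g|\le2m$ throughout $\mathcal Q$.

The points of the sum in $\mathcal Q$ form $O(dP)$ progressions with difference $n/P$, each of length $O(dP)$. Along each progression the fifth derivative of the phase has size $\asymp mT/P^5$, and $\Xi$ has total variation $O(1)$. The right-hand side of \eqref{HB} increases with $N$. So, by partial summation, $\mathcal Q$ contributes
\begin{equation*}
\ll d^2P^{2+\epsilon}\bigl((T/P^5)^{1/20}+(dP)^{-1/20}+d^{-3/25}T^{-1/50}\bigr).
\end{equation*}
Every term contains a positive power of $d$, and we can sum over the dyadic sizes.
\end{proof}

\section{Estimate for the theta sums}\label{sec:5}

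Since $t/H^2=t^{2\theta}$, Lemma \ref{lem:vdc} reduces Lemma \ref{lem:key} to the bound
\begin{equation}\label{goal}
\Sigma\ll t^\epsilon .
\end{equation}
We prove this for Cases I and II together.

\subsection{Analysis of the error terms}
The origin contributes $\omega(0)\|f\|_2^2\ll1$ to $\Sigma$. Every other point of $\Lambda$ has either $|a|\gg Y$, or $a=0$ and $|b|\gg1/Y$. Therefore it satisfies $R\gg1/Y\ge1/H$, and Lemma \ref{lem:stat} applies whenever $\omega(h/H)\ne0$.

For fixed $a$ the variable $b$ runs over a translate of $Y^{-1}L^*$. Hence for $X\gg1/Y$ we have
\begin{equation}\label{count}
\#\{(a,b)\in\Lambda:\ R\le X\}\ll(1+X^2/Y^2)(XY)^2=X^2(X^2+Y^2),
\end{equation}
uniformly in $B$. By a dyadic subdivision, the points with $|h|/|\nu|\notin[C^{-1},C]$ contribute
\begin{equation*}
\ll t^{-5}\sum_{X=2^j\gg1/H}X^{-8}(X^2+H^2)\ll t^{-5}H^{10}\ll1.
\end{equation*}
All the remaining points have $R\ll H$. By \eqref{count}, the error term in \eqref{asymp} contributes $O\bigl(t^{-1}(H^4+H^2\log t)\bigr)=O(1)$.

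\subsection{Analysis of the oscillating terms}
Fix a smooth function $\psi$, supported in $[1/2,2]$, with $\sum_{j\in\Z}\psi(r/2^j)=1$ for $r>0$. We have shown that $\Sigma=\sum_X\Sigma(X)+O(1)$, where $X$ runs over $O(\log t)$ powers of two with $1/Y\ll X\ll H$, and
\begin{equation*}
\Sigma(X):=\sum_{(a,b)\in\Lambda}\xi(a,b)\,\psi(R/X)\,\omega(h/H)\frac{U(|h|/|\nu|)}{\sqrt t\,|h|}\cos\Phi(h,\nu).
\end{equation*}
Only $O(1+X^2/Y^2)$ values of $a$ occur. Fix one of them and put
\begin{equation*}
\beta:=b/X,\quad (h_0,\nu_0):=(h,\nu)/X,\quad P:=XY,\quad T:=2X\sqrt{t/\pi}.
\end{equation*}
Then $\beta$ runs over a translate of $P^{-1}L^*$, and $|h_0|\asymp|\nu_0|\asymp1$ on the support of the summand. The weight is $(\sqrt t\,X)^{-1}$ times a smooth function of $\beta$ whose derivatives are $O(1)$, because $X\ll H$.

A fixed partition of unity in $(h_0,\nu_0)$ splits the sum into $O(1)$ pieces. We choose it so that $\sqrt{h_0\bar\nu_0}$ has a smooth branch on a fixed neighbourhood of each piece. There \eqref{Phi} gives
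\begin{equation*}
2\cos\Phi=e(Tg)+e(-Tg),\qquad g(\beta)=\Re\sqrt{h_0\bar\nu_0}+O(X^2/t),
\end{equation*}
and the error term obeys the same bound after differentiation in $\beta$. We have $X^2/t\ll t^{-39/59}$, whereas $P^{-1/2}\gg1/H=t^{-10/59}$. So, by Lemma \ref{lem:fifth}, the functions $\pm g$ satisfy the hypothesis of Lemma \ref{lem:sum} with $\Sc=\Sc(a/X)$. The factor $\xi(a,b)$ is a unimodular constant times $e(\ell\cdot\beta)$ for some $\ell$. Consequently,
\begin{align*}
\Sigma(X)&\ll t^\epsilon\,\frac{(1+X^2/Y^2)P^2}{\sqrt t\,X}\bigl((T/P^5)^{1/20}+P^{-1/20}+T^{-1/50}\bigr)\\
&\ll t^{-1/2+\epsilon}H^2X\bigl(t^{1/40}X^{-1/5}+X^{-1/20}+t^{-1/100}X^{-1/50}\bigr).
\end{align*}
In the second line we used $P\gg X$ and $X^2+Y^2\ll H^2$. The last expression increases with $X$. Since $X\ll H$ and $H^3t^{-1/2}=t^{1/118}$, we arrive at
\begin{equation*}
\Sigma(X)\ll t^{1/118+\epsilon}\bigl(t^{-21/2360}+t^{-1/118}+t^{-79/5900}\bigr)\ll t^\epsilon,
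\end{equation*}
because $1/118=20/2360=50/5900$. This proves \eqref{goal}, and with it Lemma \ref{lem:key}.

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:dihedral}]
By Lemmas \ref{lem:reduce} and \ref{lem:invariance}, it is enough to show that $\vartheta_\mu(z)\ll t^{\theta+\epsilon}$ for all $\fb$ and $\mu$ when $y\ge\sqrt3/2$.

If $y\ge H^2$, this follows from Lemma \ref{lem:cusp}, since $\sqrt t/H=t^\theta$. If $y<H^2$, we observe that \eqref{vartheta} is the sum $\Theta(\tilde f)$ with
\begin{equation*}
Y=\sqrt y,\qquad u_0=\sqrt y\,\mu,\qquad B=\frac xy\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation*}
Here $1/2\le Y\le H$, so Lemma \ref{lem:key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eis}]
Let $L_z:=y^{-1/2}(\Z+\Z z)$ and
\begin{equation*}
Z(z,s):=\sum_{0\ne v\in L_z}|v|^{-2s}=2\zeta(2s)E(z,s).
\end{equation*}
Every positive definite form is a positive multiple of $|m+nz|^2/y$ for some $z\in\Hh$, and $1/\zeta(1+2it)\ll\log t$. It therefore suffices to bound $Z(z,1/2+it)$ uniformly for $z\in\Omega$. For such $z$ the lattices $L_z$ lie in a compact set.

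The approximate functional equation (see \cite[(2.1)]{Bl} and \cite[Theorem 5.3, Proposition 5.4]{IK}) gives
\begin{equation}\label{afe}
Z(z,1/2+it)\ll1+\Bigl|\sum_{0\ne v\in L_z}|v|^{-1-2it}V_t(|v|^2)\Bigr|,
\end{equation}
where $r^jV_t^{(j)}(r)\ll_{j,A}(1+r/t)^{-A}$ for all $j,A\ge0$. Only one sum appears because $L_z$ is isometric to its dual, so that the dual sum is the complex conjugate of this one.

Insert $\psi(|v|/M)$ into \eqref{afe}, where $M\gg1$ is a power of two, and call the resulting sum $S(M)$. Trivially $S(M)\ll M$, so the range $M\le t^\theta$ contributes $O(t^\theta)$. For $M>t^\theta$ put $Y:=\sqrt t/M<H$. Then
\begin{equation*}
S(M)=Y^{1+2it}\sum_{u\in YL_z}f(u),
\end{equation*}
where $f$ is given by \eqref{f} with the admissible function $W(r)=\psi(r)V_t(M^2r^2)/r$. For the $O(\log t)$ values of $M$ with $Y\ge1/2$, Lemma \ref{lem:key} gives $S(M)\ll t^{\theta+\epsilon}$.

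If $Y<1/2$, let $m:=\lceil1/Y\rceil$ and split $YL_z$ into $m^2$ cosets of $mYL_z$. We have $1\le mY\le2$, and $m^2W$ is still admissible by the decay of $V_t$. Applying Lemma \ref{lem:key} to each coset, with $mY$ in place of $Y$, we obtain
\begin{equation*}
S(M)\ll m^2\cdot m^{-1}\cdot m^{-2}\,t^{\theta+\epsilon}\ll\frac{\sqrt t}M\,t^{\theta+\epsilon}.
\end{equation*}
The sum of these bounds over $M>2\sqrt t$ is $O(t^{\theta+\epsilon})$, as required.
\end{proof}

\end{document}
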